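\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\MV}{MV}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}

\newtheorem{headthm}{Theorem}
\renewcommand{\theheadthm}{\Alph{headthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
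\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Mixed multiplicities and intersection numbers on threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the numbers that occur as mixed multiplicities of multigraded domains or, equivalently, as intersection numbers of nef divisors. On surfaces the Hodge index theorem is the only constraint, up to scaling and limits. We prove that no comparable answer exists from dimension three on. Over every field, the intersection numbers of eight nef divisors on a threefold obey a sharp inequality with infinitely many linear pieces, so the closed cone that they fill is not semialgebraic. For $57$ divisors, no algorithm decides whether a polynomial inequality between these numbers is valid.

Both results also hold on compact K\"ahler threefolds. They rest on a comparison between intersection numbers and mixed volumes of modified Newton--Okounkov bodies.
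\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our aim is to show that the mixed multiplicities of multigraded domains cannot be characterized by finitely many inequalities, even when the dimension and the number of gradings are fixed.

Let $\kk$ be a field. Let $A$ be a standard $\NN^n$-graded $\kk$-domain of dimension $d+n$ with $[A]_{\ee_i}\neq0$ for all $i$. The leading form of its Hilbert polynomial is
$$
G_A(\lambda)\;=\;\sum_{|\dd|=d}\frac{1}{\dd!}\,e(\dd;A)\,\lambda^\dd\;=\;\frac1{d!}\,(\lambda_1H_1+\cdots+\lambda_nH_n)^d,
$$
where the $e(\dd;A)$ are the mixed multiplicities and the $H_i$ are the hyperplane classes on the multiprojective variety defined by $A$. Cid-Ruiz, Mohammadi and Monin \cite[Section 5]{CMM} extended $G_A$ to algebras of almost integral type with decomposable grading, and showed that it is then a limit of multiples of such forms. Building on \cite{CCLMZ}, they also determined which mixed multiplicities are positive.

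The next problem is to determine their values. Let $\cV^d_n(\kk)$ be the closure of the set of positive multiples of the forms $G_A$. Its elements are called \emph{volume polynomials} over $\kk$, and describing them is the \emph{realization problem} surveyed by Huh \cite{Huh26}. Two cases have been solved.

\begin{theorem}[\cite{BH,Sh,Huh12,HHMWW}]\label{thm_known}
Let $\kk$ be algebraically closed. Every volume polynomial over $\kk$ is Lorentzian. If $d\le2$ or $n\le2$, the converse holds; in particular, $\cV^d_n(\kk)$ is then semialgebraic.
\end{theorem}

Beyond these cases there are further constraints. They include the reverse Khovanskii--Teissier inequalities \cite{LX,JL} and the recent correlation inequalities of Huh, Micha{\l}ek, Wang and Xiao \cite{HMWX}; see also \cite{Zeng}. This raises the following question.
\begin{itemize}
\item \emph{For fixed $d$ and $n$, can the list of inequalities ever be completed?}
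\end{itemize}
We answer it negatively in every dimension $d\ge3$ and in every characteristic. We also treat the closed cone $\cK^3_n$ obtained in the same way from $n$ K\"ahler classes on compact connected K\"ahler threefolds.

\subsection{A sharp inequality with infinitely many pieces}
Let $\Lambda:(0,1]\to\RR$ be the piecewise linear function whose graph has the vertices $(1/m,1/m^2)$ for $m\in\ZZ_+$. Thus, for $m=\lfloor 1/\delta\rfloor$,
\begin{equation}\label{eq_Lambda}
\Lambda(\delta)\;=\;\frac{(2m+1)\delta-1}{m(m+1)}\;=\;\delta^2+\Big(\frac1m-\delta\Big)\Big(\delta-\frac1{m+1}\Big).
\end{equation}

\begin{headthm}\label{thm_A}
Let $\kk$ be any field.
\begin{enumerate}
\item[(i)] There are a rational affine space $\mathcal E$ of cubic forms in eight variables and affine functions $\delta,\rho$ on $\mathcal E$ such that
$$
\min\big\{\rho(P)\mid P\in\mathcal E\cap\cV^3_8(\kk),\ \delta(P)=t\big\}\;=\;\Lambda(t)\qquad\text{for all }t\in(0,1].
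$$
\item[(ii)] If $d=3$ and $n\ge8$, or if $d\ge4$ and $n\ge9$, then $\cV^d_n(\kk)$ is not semialgebraic. It is not definable in any o-minimal expansion of the real field.
\end{enumerate}
The statements for $d=3$ also hold with $\cK^3_n$ in place of $\cV^3_n(\kk)$.
\end{headthm}

By Theorem~\ref{thm_known}, the bound $d\ge3$ is optimal. The space $\mathcal E$ is written down in Setup~\ref{setup_eight}.

\subsection{Undecidability of inequalities}
One could still hope for a method that produces all valid inequalities, such as a Hodge-theoretic proof system. Our second result excludes this.

\begin{headthm}\label{thm_B}
Let $\kk$ be any field. Fix $d=3$ and $n\ge57$, or $d\ge4$ and $n\ge58$. The set of homogeneous polynomials $\Phi$ with integer coefficients such that
$$
\Phi\Big(\big(e(\dd;A)\big)_{|\dd|=d}\Big)\;\ge\;0\qquad\text{for all $\NN^n$-graded domains $A$ as above}
$$
is not recursively enumerable. In particular, no algorithm decides whether such an inequality holds for all $n$-tuples of nef divisors on $d$-dimensional projective varieties over $\kk$. For $n\ge57$, the same is true for nef classes on compact K\"ahler threefolds.
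\end{headthm}

The passage from a polygon inscribed in a parabola to Hilbert's tenth problem follows the strategy of Hatami and Norine \cite{HN} for graph densities.

\subsection{From nef classes to convex bodies}
For mixed volumes, the realization problem goes back to Heine and Shephard \cite{Sh}, and semialgebraicity is discussed in \cite[Problem 6.3]{ABS} and \cite{AS}. Results about convex bodies do not formally carry over to divisors, because divisors are more flexible. For instance, $\sum_{1\le i<j\le4}\lambda_i\lambda_j$ is a volume polynomial, but it is not a limit of area polynomials of planar bodies \cite[Section 2]{Huh26}. Moreover, a point of $\cV^d_n(\kk)$ is only a limit of data on varying varieties, so an extremal point need not come from any variety.

We overcome both difficulties with a one-sided comparison. Call a nonempty compact convex set $K\subset\RR^3_{\ge0}$ a \emph{corner} if it contains the box spanned by $0$ and any of its points. (Such sets are also called anti-blocking.)

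\begin{headthm}[Theorem~\ref{thm_compare}]\label{thm_C}
Let $X,Y,Z$ be ample classes on a projective threefold over an algebraically closed field, or K\"ahler classes on a compact K\"ahler threefold. Scale the intersection form so that $\ip{X,Y,Z}=1$. Then one can attach to all such classes $D$ a superadditive family of corners $\Delta(D)$ with
$$
6\Vol(\Delta(D))=\ip{D,D,D}\qquad\text{and}\qquad \MV\big(\Delta(D),\Delta(D),\Delta(D')\big)\le\ip{D,D,D'},
$$
such that $\Delta(X),\Delta(Y),\Delta(Z)$ contain the three unit coordinate segments.
\end{headthm}

In the projective case, $\Delta(D)$ is a Newton--Okounkov body \cite{LM,KK} modified by Blaschke's shaking operation. Complete intersection flags were used to prove inequalities by Jiang and Li \cite{JL} and by Wilms \cite{Wilms}, and the bound on mixed volumes is Wilms's argument \cite[Lemma 6.1]{Wilms}. In the K\"ahler case the manifold may contain no divisors. Unlike the transcendental Okounkov bodies of \cite{DRWXZ}, our construction there uses no flag. It relies on Tosatti's recent proof of the transcendental Morse inequality \cite{Tos}, which is not needed for the algebraic results.

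The proof of Theorem~\ref{thm_A} uses only lower bounds on volumes and upper bounds on mixed volumes, since these are what Theorem~\ref{thm_C} transfers. Such bounds can force a corner to be a pyramid. A planar corner is encoded by the measure that records the slopes of its edges. The mixed volume of two planar corners with a pyramid compares their measures after a translation. In this way, intersection numbers record how close a probability measure on $[0,1-\delta]$ is to its translate by $\delta$, and the optimum depends on $\lfloor1/\delta\rfloor$.

\subsection{Organization of the paper}
Section~\ref{sec_prelim} collects the mixed volumes and the external results that we need. Theorem~\ref{thm_C} is proved in Section~\ref{sec_corners}. Section~\ref{sec_ineq} establishes the sharp inequality, with an error term. Theorems~\ref{thm_A} and~\ref{thm_B} are deduced in Section~\ref{sec_appl}.

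\section{Notation and preliminaries}\label{sec_prelim}

For a cubic form $P$, we write $\ip{-,-,-}$ for the symmetric trilinear form with $6P(v)=\ip{v,v,v}$. Mixed volumes in $\RR^3$ are normalized by $\MV(K,K,K)=6\Vol(K)$. They are multilinear and monotone \cite[Chapter 5]{Sch}. Areas are denoted by $|\cdot|$, and $\|\cdot\|$ is the $L^2$-norm.

The coordinates on $\RR^3$ are $x,y,z$. We put $I_x=[0,\ee_x]$. For a corner $K$, let $w_x(K)$ be the maximum of $x$ on $K$, and let $K^x=K\cap\{x=0\}$, which is also the projection of $K$ along $\ee_x$. The same notation is used for $y$ and $z$. Up to permuting the coordinates,
\begin{equation}\label{eq_basic}
\MV(K,K,I_x)=2|K^x|,\qquad \MV(I_y,I_z,K)=w_x(K),\qquad \MV(I_x,I_x,K)=0.
\end{equation}

For $s,t,a\ge0$, consider the triangles and the pyramid
$$
T_s=\conv(0,s\ee_x,\ee_y),\qquad T'_t=\conv(0,t\ee_x,\ee_z),\qquad \Pi_a=\conv(0,\ee_y,a\ee_x,\ee_z,a\ee_x+\ee_z).
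$$
For a finitely supported probability measure $\mu$ on $[0,\infty)$, form the Minkowski sums
$$
T(\mu)=\sum_s\mu(\{s\})\,T_s\qquad\text{and}\qquad T'(\mu)=\sum_t\mu(\{t\})\,T'_t.
$$
The bodies $T(\mu)$ are the polygonal corners in the plane $z=0$ with $w_y=1$ that meet the line $y=1$ only at $\ee_y$. Hence every corner in this plane with $w_y=1$ contains bodies $T(\mu)$ of arbitrarily close area. The analogous statement holds for $T'(\mu)$.

\begin{lemma}\label{lem_mv}
Let $K=T(\mu)$ and $K'=T'(\mu')$, and let $F$ and $G$ be the distribution functions of $\mu$ and $\mu'$. Then:
\begin{enumerate}
\item[(i)] $\MV(K+K',K+K',\Pi_a)=4|K|+4|K'|+a+\|F-G(\cdot-a)\|^2$.
\item[(ii)] $\MV(K+I_z,K+I_z,\Pi_a)=2|K|+2a+2\int_a^\infty(1-F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The facets of $T_s+T'_t$ outside the coordinate planes are translates of $T_s$ and $T'_t$, and a parallelogram with area vector $(1,s,t)$. So $\MV(T_s,T'_t,\Pi_a)$ is the support function of $\Pi_a$ at $(1,s,t)$, namely $\max(s,t+a)$. Since $w_y(\Pi_a)=w_z(\Pi_a)=1$, we also have $\MV(K,K,\Pi_a)=2|K|$ and $\MV(K',K',\Pi_a)=2|K'|$.

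For probability measures $\mu_1,\mu_2$ on $[0,\infty)$ with distribution functions $F_1,F_2$, put
$$
J(\mu_1,\mu_2)=\iint\max(s,t)\,d\mu_1(s)\,d\mu_2(t)=\int_0^\infty(1-F_1F_2).
$$
Then $2J(\mu_1,\mu_2)=J(\mu_1,\mu_1)+J(\mu_2,\mu_2)+\|F_1-F_2\|^2$. Let $\mu'_a$ be the translate of $\mu'$ by $a$. As $\MV(T_s,T_{s'},I_z)=\max(s,s')$, we get $J(\mu,\mu)=2|K|$, and similarly $J(\mu'_a,\mu'_a)=2|K'|+a$. The left side of (i) equals $2|K|+2|K'|+2J(\mu,\mu'_a)$, so (i) follows. Since $I_z=T'_0$, the left side of (ii) equals $2|K|+2\int\max(s,a)\,d\mu(s)$, which gives (ii).
\end{proof}

Let $\cT^d_n$ be the set of forms $\Vol(\lambda_1K_1+\cdots+\lambda_nK_n)$, where the $K_i\subset\RR^d$ are rational polytopes with full-dimensional sum. By toric geometry \cite[Section 5.4]{Ful}, each of them is a positive multiple of some $G_A$, over any field, and $\cT^3_n\subset\cK^3_n$. After base change to $\overline\kk$, the components of an integral $\kk$-variety are conjugate and have the same intersection numbers. Therefore
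\begin{equation}\label{eq_sandwich}
\cT^d_n\;\subset\;\cV^d_n(\kk)\;\subset\;\cV^d_n(\overline\kk).
\end{equation}
Nef classes are limits of ample ones. So $\cV^d_n(\kk)$ contains the form $(\sum\lambda_iD_i)^d/d!$ for any nef divisors $D_i$ on an integral projective $d$-fold, and the positive multiples of the forms given by ample $\QQ$-divisors are dense in it.

We shall use three known results. For the first, let $V$ be an integral projective variety of dimension $d$ over an uncountable algebraically closed field. Fix a flag of integral subvarieties ending in a point at which all of them are smooth, and let $\nu$ be the associated valuation. For an ample $\QQ$-divisor $D$, let $\Delta_0(D)\subset\RR^d_{\ge0}$ be the closure of the set of vectors $\nu(s)/m$ with $0\ne s\in H^0(V,mD)$.

\begin{theorem}[{\cite[Theorem A and Section 4]{LM}}]\label{thm_LM}
The set $\Delta_0(D)$ is compact and convex, and has volume $D^d/d!$. One has $\Delta_0(D)+\Delta_0(D')\subset\Delta_0(D+D')$, and $\Delta_0(tD)=t\Delta_0(D)$ for rational $t>0$.
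\end{theorem}

The second combines the transcendental Morse inequality \cite{Tos} with Fujita approximation for K\"ahler classes \cite[Theorem 1.4]{Bou}.

\begin{theorem}[Tosatti, Boucksom]\label{thm_Morse}
Let $\alpha,\beta$ be nef classes on a compact K\"ahler threefold, and let $0\le\lambda<\alpha^3-3\alpha^2\beta$. Then on some K\"ahler modification the pullback of $\alpha-\beta$ is the sum of a K\"ahler class $M$ with $M^3>\lambda$ and the class of an effective $\QQ$-divisor.
\end{theorem}

\begin{theorem}[Matiyasevich; see \cite{Jones}]\label{thm_H10}
The set of polynomials $p\in\ZZ[t_1,\ldots,t_9]$ that have no zero in $\ZZ_+^9$ is not recursively enumerable.
\end{theorem}

\section{Corners attached to ample classes}\label{sec_corners}

\begin{setup}\label{setup_V}
Let $V$ be an integral projective threefold over an algebraically closed field, or a compact connected K\"ahler threefold. An \emph{ample class} is an ample $\QQ$-divisor in the first case and a K\"ahler class in the second. Let $\ip{-,-,-}$ be $c$ times the intersection form, where $c>0$. Let $X,Y,Z$ be ample classes with $\ip{X,Y,Z}=1$.
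\end{setup}

\begin{theorem}\label{thm_compare}
Assume Setup~\ref{setup_V}. There are corners $\Delta(D)$, indexed by the ample classes, such that:
\begin{enumerate}
\item[(i)] $\Delta(D)+\Delta(D')\subset\Delta(D+D')$, and $\Delta(tD)=t\Delta(D)$ for rational $t>0$.
\item[(ii)] $6\Vol(\Delta(D))=\ip{D,D,D}$.
\item[(iii)] $2|\Delta(D)^x|\ge\ip{D,D,X}$ and $w_y(\Delta(D))\ge\ip{D,X,Z}$.
\item[(iv)] $I_x\subset\Delta(X)$, $I_y\subset\Delta(Y)$ and $I_z\subset\Delta(Z)$.
\item[(v)] $\MV(\Delta(D),\Delta(D),\Delta(D'))\le\ip{D,D,D'}$.
\end{enumerate}
\end{theorem}

Part (v) follows from (i) and (ii). Indeed, for rational $t\ge0$ we have
$$
6\Vol\big(\Delta(D)+t\Delta(D')\big)\;\le\;\ip{D+tD',D+tD',D+tD'},
$$
with equality at $t=0$, and we compare the derivatives there. The inclusion $I_y\subset\Delta(Y)$ follows from (iii). We prove the remaining statements separately in the two cases.

\subsection{The projective case}
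We may enlarge the field to an uncountable one. Choose $r$ such that $rX$ and $rZ$ are very ample. By Bertini's theorem, there are $V_1\in|rX|$ and $H\in|rZ|$ such that $V_1$ and $V_2=V_1\cap H$ are integral. A smooth point $p$ of $V_2$ is also smooth on $V_1$ and $V$. Let $\nu=(\nu_1,\nu_2,\nu_3)$ be the valuation of the flag $V_1\supset V_2\supset\{p\}$. Let $\Delta_1(D)$ be the image of $\Delta_0(D)$ under
$$
x=r\nu_1,\qquad z=r\nu_2,\qquad y=c\nu_3/r^2.
$$
This map multiplies volumes by $c$, so $\Delta_1$ satisfies (i) and (ii) by Theorem~\ref{thm_LM}.

Every $\Delta_1(D)$ contains $0$. The equations of $V_1$ and $H$ have values $(1,0,0)$ and $(0,1,0)$, so $I_x\subset\Delta_1(X)$ and $I_z\subset\Delta_1(Z)$. By Serre vanishing, sections of large multiples of $D$ extend from $V_1$ and $V_2$ to $V$. Hence $\Delta_0(D)$ contains $\{0\}\times\Delta_0(D|_{V_1})$ and $\{(0,0)\}\times[0,D\cdot V_2]$. By Theorem~\ref{thm_LM} on $V_1$, the section of $\Delta_1(D)$ by $x=0$ has area at least $\ip{D,D,X}/2$. Also, $\Delta_1(D)$ contains $\ip{D,X,Z}\,I_y$.

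It remains to turn these bodies into corners. For a compact convex $K\subset\RR^3_{\ge0}$, the \emph{shaking} $S_xK$ is obtained by sliding each chord parallel to $\ee_x$ until it starts on the plane $x=0$. Chord lengths are concave and upper semicontinuous, so $S_xK$ is compact and convex. The operation preserves volumes and inclusions, commutes with dilations, and fixes corners. Moreover, $S_xK+S_xK'\subset S_x(K+K')$.

If $K$ is closed under decreasing one coordinate towards $0$, then so is its shaking in another direction, because the chords are nested. Therefore $\Delta(D)=S_yS_zS_x\Delta_1(D)$ is a corner. The area of the section by $x=0$ does not decrease under $S_x$, and it is preserved by $S_z$ and $S_y$. Thus $\Delta$ satisfies (i)--(iv).\qed

\subsection{The K\"ahler case}
A \emph{model} is a compact K\"ahler manifold with a bimeromorphic morphism onto $V$. Any two models are dominated by a third, and we identify classes and divisors with their pullbacks. For real $(1,1)$-classes on models, put
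$$
a\cdot b=\ip{a,b,X}\qquad\text{and}\qquad \cP=\{a\mid a\cdot a\ge0,\ a\cdot Z\ge0\}.
$$
We treat this pairing as the intersection form of a surface in the class $X$. By the Hodge index theorem, it has exactly one positive eigenvalue on each model. So $\cP$ is a convex cone on which the pairing is non-negative. If $a\cdot a>0$ and $a\cdot b>0$ for some $b\in\cP$, then $a\in\cP$. Distinct prime divisors on a model have non-negative product.

Call $N\in\cP$ \emph{weakly nef} if $N\cdot E\ge0$ for all effective divisors $E$ on a model carrying $N$. By the projection formula, this does not depend on the model. Nef classes are weakly nef. Write $a\preceq b$ if $b-a$ is the class of an effective $\RR$-divisor on some model. On weakly nef classes, both $N\cdot N$ and $N\cdot Z$ are monotone for $\preceq$. The next lemma repeats arguments of Zariski and Bauer \cite{Bau} for surfaces.

\begin{lemma}\label{lem_Zariski}
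\begin{enumerate}
\item[(i)] The weakly nef classes $N\preceq a$, if any, form a directed set.
\item[(ii)] If $a\in\cP$ and $a\cdot a>0$, there is a weakly nef $N\preceq a$ with $N\cdot N\ge a\cdot a$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Write $a=N_i+E_i$ for $i=1,2$ on a common model. Put $E=\min(E_1,E_2)$ and $N=a-E=N_i+(E_i-E)$. Each prime divisor is absent from one of the divisors $E_i-E$, so it pairs non-negatively with $N$. Then $N\cdot N\ge N\cdot N_1\ge N_1\cdot N_1\ge0$ and $N\cdot Z\ge0$. So $N$ is weakly nef.

(ii) Fix a model carrying $a$. Consider the finite sets $\Sigma$ of prime divisors with negative definite intersection matrix such that the projection of $a$ to $\Sigma^\perp$ has the form $N=a-E$, with $E$ effective and supported on $\Sigma$. The empty set qualifies, and the size of $\Sigma$ is at most $h^{1,1}$. Choose $\Sigma$ maximal. Then $N\cdot a=N\cdot N\ge a\cdot a>0$, so $N\in\cP$.

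Suppose that $N\cdot E_0<0$ for a prime divisor $E_0$. An effective divisor supported on $\Sigma'=\Sigma\cup\{E_0\}$ and involving $E_0$ pairs negatively with $N$. It therefore lies outside $\cP$ and has negative square. Since the off-diagonal entries are non-negative, the matrix of $\Sigma'$ is negative definite, and its inverse has non-positive entries. Projecting $N$ to $\Sigma'^\perp$ thus subtracts an effective divisor. This contradicts maximality.
\end{proof}

Let $M$ be nef and $z\ge0$. Let $f_M(z)$ and $v_M(z)$ be the suprema of $N\cdot Z$ and $N\cdot N$ over the weakly nef $N\preceq M-zZ$. Empty suprema are taken to be $0$. Both functions are non-increasing and vanish for large $z$, and $v_M(0)=M\cdot M$. For $t>0$ we claim that
\begin{equation}\label{eq_two}
2t\,f_M(z+t)\;\le\;v_M(z)-v_M(z+t)\;\le\;2t\,f_M(z).
\end{equation}
For the first inequality, Lemma~\ref{lem_Zariski}(i) lets us approach both suprema at $z+t$ with the same $N$; then use $N+tZ$ at $z$. The second is trivial unless $v_M(z)>2tf_M(z)$. In that case take $N$ with $N\cdot N>2tf_M(z)$ close to $v_M(z)$. The class $a=N-tZ$ satisfies $a\cdot a\ge N\cdot N-2tf_M(z)>0$ and $a\cdot N>0$, so Lemma~\ref{lem_Zariski}(ii) applies to it. Taking Riemann sums in \eqref{eq_two} gives
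\begin{equation}\label{eq_area}
\int_0^\infty f_M\;=\;\tfrac12\,M\cdot M.
\end{equation}

We repeat this one dimension higher, in the spirit of \cite{BFJ}. Let $D$ be a K\"ahler class and $x\ge0$. Let $\cM_D(x)$ be the set of nef classes $M$ on models such that $D-xX-M$ is the class of an effective $\QQ$-divisor.

Any two elements $M_1,M_2\in\cM_D(x)$ have an upper bound in $\cM_D(x)$. To see this, let $E_1,E_2$ be the corresponding divisors, and principalize $\mathcal O(-rE_1)+\mathcal O(-rE_2)$ for a divisible $r$. With $E=\min(E_1,E_2)$, the divisors $E_i-E$ now have disjoint supports. Put $M=D-xX-E=M_i+(E_i-E)$. For any K\"ahler class $\omega$ on this model, $M+\omega$ contains two positive currents that are smooth outside these respective supports. The maximum of their potentials is bounded, so $M+\omega$ is nef. Hence $M$ is nef.

Let $u(x)$ and $q(x)$ be the suprema over $\cM_D(x)$ of $\ip{M,M,M}$ and $M\cdot M$. Both quantities are monotone for $\preceq$ on nef classes. The proof of \eqref{eq_two}, with Theorem~\ref{thm_Morse} in place of Lemma~\ref{lem_Zariski}(ii), gives
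$$
3t\,q(x+t)\;\le\;u(x)-u(x+t)\;\le\;3t\,q(x).
$$
Consequently, $3\int_0^\infty q=u(0)=\ip{D,D,D}$.

Let $\Omega(D)$ be the set of $(x,y,z)\in\RR^3_{\ge0}$ for which there are $M\in\cM_D(x)$ and a weakly nef $N\preceq M-zZ$ with $y\le N\cdot Z$. These sets are bounded and satisfy (i). They are closed under decreasing coordinates, because we may add multiples of $X$ to $M$ and $N$, and multiples of $Z$ to $N$. So the closure $\Delta(D)$ of $\Omega(D)$ is a corner, and its interior lies in $\Omega(D)$.

Up to a null set, the slice of $\Omega(D)$ at $x$ is the directed union of the regions under the monotone functions $f_M$, for $M\in\cM_D(x)$. By \eqref{eq_area} it has area $q(x)/2$, and (ii) follows. Taking $x=0$ and $M=D$ gives the first part of (iii), and taking also $N=D$ gives the second. Finally, $M=N=0$ shows that $\ee_x\in\Delta(X)$, and $M=Z$, $N=0$ shows that $\ee_z\in\Delta(Z)$.\qed

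\section{A sharp inequality for eight classes}\label{sec_ineq}

\begin{setup}\label{setup_eight}
Let $P$ be a cubic form on $\RR^8$, with basis vectors named $X,Y,Z,L,L',C_1,C_2,C_3$, and assume that $\ip{X,Y,Z}=1$. Let $\delta\in(0,1]$, and put $a_1=1$, $a_2=1+\delta$ and $a_3=2-\delta$. Define
\begin{align*}
\ww(D)&=\big(\ip{D,Y,Z},\ \ip{D,X,Z},\ \ip{D,X,Y}\big),\\
\rho_i&=\ip{L+L',L+L',C_i}-2\ip{L,L,Z}-2\ip{L',L',Y}-a_i .
\end{align*}
Let $(\mathrm E_\delta)$ be the following system of linear equations in the coefficients of $P$:
\begin{enumerate}
\item[(E1)] $\ip{X,X,D}=\ip{Y,Y,D}=\ip{Z,Z,D}=0$ for each basis vector $D$.
\item[(E2)] $\ww(L)=(\frac{3-\delta}2,1,0)$, $\ \ww(L')=(\frac{1-\delta}2,0,1)$, and $\ww(C_i)=(a_i,1,1)$ for $i=1,2,3$.
\item[(E3)] $\ip{C_i,C_i,C_i}=2a_i$, $\ \ip{C_i,C_i,Z}=a_i$, and $\ip{C_i,C_i,X}=1$ for $i=1,2,3$.
\item[(E4)] $\ip{L+Z,L+Z,C_3}=\ip{L,L,Z}+2a_3$.
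\item[(E5)] $\rho_1=0$.
\end{enumerate}
\end{setup}

\begin{theorem}\label{thm_main}
There are absolute constants $\eps_0,\kappa_0>0$ with the following property. Assume Setup~\ref{setup_eight}, with $P\in\cV^3_8(\kk)$ for some field $\kk$ or with $P\in\cK^3_8$. If every equation of $(\mathrm E_\delta)$ holds up to an error of at most $\eps$, where $0\le\eps<\eps_0$, then
$$
\rho_2\;\ge\;\Lambda(\delta)-\kappa_0\,\eps^{1/12}.
$$
\end{theorem}

The function $\Lambda$ enters through the following lemma.

\begin{lemma}\label{lem_window}
Let $G$ be the distribution function of a probability measure on $[0,1-\delta]$. Then $\|G-G(\cdot-\delta)\|^2\ge\Lambda(\delta)$. With $m=\lfloor1/\delta\rfloor$, equality holds for
$$
\mu_\delta\;=\;\sum_{j=0}^{m-1}\frac{m-j}{m(m+1)}\,\big([j\delta]+[1-\delta-j\delta]\big),
$$
where $[s]$ is the unit mass at $s$.
\end{lemma}
\begin{proof}
The function $g=G-G(\cdot-\delta)$ vanishes outside $[0,1)$, and $\sum_{j\ge0}g(u+j\delta)=1$ for $u\in[0,\delta)$. Put $\theta=1-m\delta\in[0,\delta)$. The sum has at most $m+1$ non-zero terms if $u<\theta$, and at most $m$ otherwise. By the Cauchy--Schwarz inequality,
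$$
\|g\|^2\;\ge\;\frac{\theta}{m+1}+\frac{\delta-\theta}{m}\;=\;\Lambda(\delta).
$$
The measure $\mu_\delta$ is the sum of masses $\frac{m-j}{m(m+1)}$ at $j\delta$ and $\frac{j+1}{m(m+1)}$ at $j\delta+\theta$, for $0\le j<m$. So its function $g$ equals $\frac1{m+1}$ on $[j\delta,j\delta+\theta)$ for $0\le j\le m$, and $\frac1m$ on the rest of $[0,1)$. This gives equality.
\end{proof}

\begin{example}\label{ex_sharp}
Let $\mu$ be the translate of $\mu_\delta$ by $1$. Let $P$ be the volume polynomial of the polytopes
$$
X=I_x,\quad Y=I_y,\quad Z=I_z,\quad L=T(\mu),\quad L'=T'(\mu_\delta),\quad C_i=\Pi_{a_i}.
$$
The measure $\mu_\delta$ has mean $(1-\delta)/2$ by symmetry, so (E1)--(E3) follow from \eqref{eq_basic}. Since $\mu$ is supported on $[1,a_3]$, Lemma~\ref{lem_mv}(ii) gives (E4). Lemma~\ref{lem_mv}(i) gives $\rho_1=0$ and, together with Lemma~\ref{lem_window}, $\rho_2=\Lambda(\delta)$. If $\delta$ is rational, then $P\in\cT^3_8$. In general, $P$ lies in the closure of $\cT^3_8$.
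\end{example}

We turn to the proof of Theorem~\ref{thm_main}. By \eqref{eq_sandwich} and continuity, and after increasing $\eps$ slightly, we may assume that $P$ is given by eight ample classes as in Setup~\ref{setup_V}, and that $\eps=\eta^2$ with $\eta>0$ rational and small. Let $\Delta$ be given by Theorem~\ref{thm_compare}. All implied constants below are absolute.

\begin{lemma}\label{lem_width}
Let $D\ne0$ be a combination of the eight classes with rational coefficients in $[0,1]$. Then the widths $w_x,w_y,w_z$ of $\Delta(D)$ exceed the three entries of $\ww(D)$ by at most $O(\eps)$. All intersection numbers of the eight classes are $O(1)$.
\end{lemma}
\begin{proof}
Since $I_y+I_z\subset\Delta(Y+Z)$, we obtain from \eqref{eq_basic}, Theorem~\ref{thm_compare}(v) and (E1) that
$$
2w_x(\Delta(D))\;\le\;\ip{Y+Z,Y+Z,D}\;=\;2\ip{D,Y,Z}+O(\eps).
$$
The other two widths are treated in the same way. If $D$ is the sum of the eight classes, (E1) and (E2) now show that $\Delta(D)$ is bounded. So $\ip{D,D,D}=O(1)$, and this is a sum of positive terms that include all the intersection numbers.
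\end{proof}

The next lemma is a stability version of Favard's inequality for concave functions.

\begin{lemma}\label{lem_pyramid}
For $i=1,2,3$ one has $(1-O(\eps^{1/6}))\,\Pi_{a_i}\subset\Delta(C_i)$.
\end{lemma}
\begin{proof}
Put $a=a_i\in[1,2]$ and $B=\Delta(C_i)$. Let $h=w_y(B)$, $\alpha=2|B^z|$ and $\beta=2|B^x|$. By Theorem~\ref{thm_compare}, \eqref{eq_basic}, (E2) and (E3),
\begin{equation}\label{eq_four}
h\ge1-\eps,\qquad \alpha\le a+\eps,\qquad \beta\le1+\eps,\qquad 6\Vol(B)\ge2a-\eps.
\end{equation}
Let $B^*$ be obtained from $B$ by multiplying $x,y,z$ by $h/\alpha$, $1/h$, $h/\beta$. Then
$$
\Vol(B^*)=\frac{h\Vol(B)}{\alpha\beta}\ge\frac13-O(\eps).
$$
For $y\in[0,1]$, let $f(y)$ and $g(y)$ be the maxima of $x$ and $z$ on the slice of $B^*$ at $y$. These functions are concave and non-increasing, with $\int f=\int g=1/2$. Moreover, $B^*$ lies in $Q=\{0\le x\le f(y),\ 0\le z\le g(y)\}$.

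Put $\ell(y)=1-y$. The concave function $f-\ell$ is non-negative at $1$, so it is non-negative exactly on an interval $[y_0,1]$. Thus $(f-f(y_0))(\ell-f)\ge0$ everywhere. Integrating gives $\int f^2\le\int f\ell$, and hence $\|f-\ell\|^2\le\frac13-\int f^2$. The same holds for $g$, so
$$
\|f-\ell\|^2+\|g-\ell\|^2\;\le\;\frac23-2\int fg\;\le\;\frac23-2\Vol(B^*)\;\le\;O(\eps).
$$
In particular $\Vol(B^*)\le1/3$, and therefore all four inequalities in \eqref{eq_four} are equalities up to $O(\eps)$.

By Cauchy--Schwarz, $\Vol(Q\setminus\Pi_1)=O(\eps^{1/2})$. As $\Vol(\Pi_1)=1/3$, it follows that $\Vol(\Pi_1\setminus B^*)=O(\eps^{1/2})$. The subset $(1-\theta)(\ee_x+\ee_z)+\theta\Pi_1$ of $\Pi_1$ has volume $\theta^3/3$, so it meets $B^*$ for some $\theta=O(\eps^{1/6})$. The corner $B^*$ then contains $(1-\theta)(\ee_x+\ee_z)$ and $\ee_y$, and so it contains $(1-\theta)\Pi_1$. Undoing the scaling completes the proof.
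\end{proof}

\begin{lemma}\label{lem_planar}
There are finitely supported probability measures $\mu,\mu'$ on $[0,\infty)$ such that $K=T(\mu)$ and $K'=T'(\mu')$ satisfy
\begin{align*}
(1-O(\eta))K&\subset\Delta(L+\eta Z),& 2|K|&\ge\ip{L,L,Z}-O(\eta),\\
(1-O(\eta))K'&\subset\Delta(L'+\eta Y),& 2|K'|&\ge\ip{L',L',Y}-O(\eta).
\end{align*}
\end{lemma}
\begin{proof}
Let $B=\Delta(L+\eta Z)$. By Lemma~\ref{lem_width}, $w_z(B)\le\eta+O(\eta^2)$ and $w_y(B)\le1+O(\eta^2)$. Since intersection numbers of ample classes are positive, parts (ii) and (iii) of Theorem~\ref{thm_compare} give
$$
w_z(B)\,|B^z|\;\ge\;\Vol(B)\;\ge\;\frac\eta2\ip{L,L,Z},\qquad w_y(B)\,w_z(B)\;\ge\;|B^x|\;\ge\;\eta\ip{L,Z,X}\;\ge\;\eta(1-\eps).
$$
Hence $2|B^z|\ge\ip{L,L,Z}-O(\eta)$ and $w_y(B)=1+O(\eta)$. Choose $K=T(\mu)$ inside $B^z/w_y(B)$, losing at most $\eta$ in area. For $K'$, exchange the roles of $y$ and $z$.
\end{proof}

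\begin{proof}[Proof of Theorem~\ref{thm_main}]
Let $K,K'$ be as in Lemma~\ref{lem_planar}, and let $F,G$ be the distribution functions of $\mu,\mu'$. By superadditivity,
$$
(1-O(\eta))(K+K')\subset\Delta(L+L'+\eta Y+\eta Z),\qquad (1-O(\eta))(K+I_z)\subset\Delta(L+Z+\eta Z).
$$
Theorem~\ref{thm_compare}(v), Lemma~\ref{lem_width} and Lemma~\ref{lem_pyramid} therefore give
\begin{align*}
\MV(K+K',K+K',\Pi_{a_i})&\le\ip{L+L',L+L',C_i}+O(\eps^{1/6}),\\
\MV(K+I_z,K+I_z,\Pi_{a_3})&\le\ip{L+Z,L+Z,C_3}+O(\eps^{1/6}).
\end{align*}
Insert Lemma~\ref{lem_mv}, the lower bounds on $|K|$ and $|K'|$, and (E4). We obtain
\begin{equation}\label{eq_key}
\|F-G(\cdot-a_i)\|^2\le\rho_i+O(\eps^{1/6})\qquad\text{and}\qquad\int_{a_3}^\infty(1-F)=O(\eps^{1/6}).
\end{equation}

Put $G_1=G(\cdot-1)$. By (E5) and \eqref{eq_key}, $\|F-G_1\|=O(\eps^{1/12})$. Let $G_0$ equal $G_1$ on $(-\infty,a_3)$ and equal $1$ on $[a_3,\infty)$. It is the distribution function of a probability measure on $[1,2-\delta]$. Since $(1-F)^2\le1-F$,
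$$
\|G_0-G_1\|\;\le\;\Big(\int_{a_3}^\infty(1-F)\Big)^{1/2}+\|F-G_1\|\;=\;O(\eps^{1/12}).
$$
By Lemma~\ref{lem_window} and the triangle inequality,
$$
\Lambda(\delta)^{1/2}\;\le\;\|G_0-G_0(\cdot-\delta)\|\;\le\;\|F-G(\cdot-a_2)\|+O(\eps^{1/12}).
$$
As $\Lambda\le1$, this gives $\|F-G(\cdot-a_2)\|^2\ge\Lambda(\delta)-O(\eps^{1/12})$. The theorem now follows from \eqref{eq_key} with $i=2$.
\end{proof}

\section{Application to volume polynomials}\label{sec_appl}

We first reduce to cubic forms. Let $r\ge3$. Suppose that $d=3$ and $n\ge r$, or that $d\ge4$ and $n\ge r+1$. Let $\Theta$ be the linear map on forms of degree $d$ that applies $(\partial/\partial\lambda_{r+1})^{d-3}$ and then sets all variables after $\lambda_r$ equal to zero.

\begin{lemma}\label{lem_reduce}
One has $\cT^3_r\subset\Theta(\cT^d_n)$ and $\Theta(\cV^d_n(\kk))\subset\cV^3_r(\overline\kk)$. For $d=3$, also $\Theta(\cK^3_n)\subset\cK^3_r$.
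\end{lemma}
\begin{proof}
The case $d=3$ is clear, so let $d\ge4$. Given $r$ rational polytopes in $\RR^3$, add the standard simplex of a complementary $\RR^{d-3}$ as the next polytope, and let the remaining ones be points. This proves the first inclusion. For the second, it suffices to consider ample $\QQ$-divisors $D_i$ over $\overline\kk$. By Bertini's theorem, $d-3$ general members of a very ample multiple of $D_{r+1}$ meet in an integral threefold. The restrictions of $D_1,\ldots,D_r$ to it give a positive multiple of $\Theta(P)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_A}]
(i) Define $\delta(P)=\ip{C_2,Y,Z}-1$. Let $\mathcal E$ be cut out by $\ip{X,Y,Z}=1$ and by the system $(\mathrm E_\delta)$ with $\delta=\delta(P)$ substituted. Let $\rho=\rho_2$. Theorem~\ref{thm_main} with $\eps=0$ gives $\rho\ge\Lambda(\delta)$, and Example~\ref{ex_sharp} attains this bound.

(ii) Let $\mathcal S$ be $\cV^d_n(\kk)$ or $\cK^3_n$, and take $r=8$. Consider
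$$
\mathcal D=\big\{t\in(0,1]\mid \text{there is }P\in\mathcal E\cap\Theta(\mathcal S)\text{ with }\delta(P)=t\text{ and }\rho(P)=t^2\big\}.
$$
By Lemma~\ref{lem_reduce} and Theorem~\ref{thm_main}, each $t\in\mathcal D$ satisfies $t^2\ge\Lambda(t)$, so $1/t$ is an integer by \eqref{eq_Lambda}. Conversely, $1/m\in\mathcal D$ for all $m\in\ZZ_+$ by Example~\ref{ex_sharp}. So $\mathcal D$ is infinite and discrete. If $\mathcal S$ were definable in an o-minimal structure, then $\mathcal D$ would be a finite union of points and intervals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_B}]
Given $p\in\ZZ[t_1,\ldots,t_9]$, we shall compute a homogeneous integer polynomial $\Phi_p$ in the coefficients of a cubic form in $57$ variables such that:
\begin{enumerate}
\item[(a)] if $p$ has no zero in $\ZZ_+^9$, then $\Phi_p\ge0$ on $\cV^3_{57}(\overline\kk)\cup\cK^3_{57}$;
\item[(b)] if $p$ has a zero in $\ZZ_+^9$, then $\Phi_p$ takes a negative value on $\cT^3_{57}$.
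\end{enumerate}
By Lemma~\ref{lem_reduce}, the inequality $\Phi_p\circ\Theta\ge0$ is then valid if and only if $p$ has no zero in $\ZZ_+^9$. The result will follow from Theorem~\ref{thm_H10}.

Name the basis vectors $X,Y,Z$ and $L_j,L'_j,C_{1j},C_{2j},C_{3j},U_j$ for $1\le j\le9$. We first work on the hyperplane $\ip{X,Y,Z}=1$. Put
$$
\xi_j=1+\ip{U_j,Y,Z},\qquad \delta_j=1/\xi_j,\qquad S=\xi_1+\cdots+\xi_9.
$$
For each $j$, consider the system $(\mathrm E_{\delta_j})$ for the eight vectors $X,Y,Z,L_j,L'_j,C_{1j},C_{2j},C_{3j}$, together with the equation $\rho_2=\delta_j^2$. Let $R$ be the sum of the squares of the errors in all these equations, over all $j$.

Let $P$ be a point of $\cV^3_{57}(\overline\kk)\cup\cK^3_{57}$ on the hyperplane. Then $\xi_j\ge1$, so $\delta_j\in(0,1]$. We claim that there is an absolute integer $\kappa$ such that
\begin{equation}\label{eq_dist}
\dist(\xi_j,\ZZ)\;\le\;\kappa\,\xi_j^4\,R^{1/24}.
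\end{equation}
If $R^{1/2}\ge\eps_0$, this is trivial for large $\kappa$. Otherwise, apply Theorem~\ref{thm_main} with $\eps=R^{1/2}$. With $m=\lfloor\xi_j\rfloor$, it gives, by \eqref{eq_Lambda},
$$
\frac{\dist(\xi_j,\ZZ)}{4\xi_j^4}\;\le\;\frac{(\xi_j-m)(m+1-\xi_j)}{\xi_j^2\,m(m+1)}\;=\;\Lambda(\delta_j)-\delta_j^2\;\le\;R^{1/2}+\kappa_0R^{1/24}.
$$
This proves the claim. We fix $\kappa$ once and for all.

Let $e$ be the degree of $p$, and let $c_p$ be $e$ times the sum of the absolute values of its coefficients. Define
$$
\Psi_p\;=\;4\,p(\xi)^2+\big(2\kappa\,c_p\,S^{e+4}\big)^{24}R-1.
$$
Let $\mathbf m\in\ZZ_+^9$ be a lattice point nearest to $\xi$. Both points lie in $[1,S]^9$, so the mean value theorem and \eqref{eq_dist} give
$$
|p(\xi)-p(\mathbf m)|\;\le\;\kappa\,c_p\,S^{e+4}R^{1/24}.
$$
If $p$ has no zero in $\ZZ_+^9$, then $|p(\mathbf m)|\ge1$. Hence either $|p(\xi)|$ or the right side above is at least $1/2$, and in both cases $\Psi_p\ge0$.

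Suppose instead that $p(m_1,\ldots,m_9)=0$ with all $m_j\in\ZZ_+$. Take the rational polytopes of Example~\ref{ex_sharp} for $\delta_j=1/m_j$, and let $U_j=(m_j-1)I_x$. Then $\xi_j=m_j$ and $R=0$, so $\Psi_p=-1$.

Finally, multiply $\Psi_p$ by $(\xi_1\cdots\xi_9)^4$ and by a positive integer to clear denominators, and homogenize with respect to $\ip{X,Y,Z}$. The result is $\Phi_p$. It satisfies (b). It satisfies (a) because the forms with $\ip{X,Y,Z}>0$ are dense in both cones.
\end{proof}

\begin{remark}
Taking closures is not the source of these phenomena. The proofs of Theorem~\ref{thm_A}(ii) and Theorem~\ref{thm_B} apply to every set $\mathcal S$ with $\cT^d_n\subset\mathcal S\subset\cV^d_n(\overline\kk)$. This includes the positive multiples of the forms $G_A$ of standard graded domains, and those of the algebras with decomposable grading of \cite{CMM}.
\end{remark}

\begin{remark}
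We do not know whether $\cV^3_n(\kk)$ is semialgebraic for $3\le n\le7$, or whether $\cV^d_3(\kk)$ is semialgebraic for every $d$. In the K\"ahler setting our results are limited to threefolds, because Lemma~\ref{lem_reduce} uses hyperplane sections.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABS} G.~Averkov, C.~Borger and I.~Soprunov, \emph{Inequalities between mixed volumes of convex bodies: volume bounds for the Minkowski sum}, arXiv:2002.03065.

\bibitem{AS} G.~Averkov and I.~Soprunov, \emph{Pl\"ucker-type inequalities for mixed areas and intersection numbers of curve arrangements}, arXiv:2112.13128.

\bibitem{Bau} T.~Bauer, \emph{A simple proof for the existence of Zariski decompositions on surfaces}, J. Algebraic Geom. 18 (2009), 789--791.

\bibitem{Bou} S.~Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. 13 (2002), 1043--1063.

\bibitem{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. 18 (2009), 279--308.

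\bibitem{BH} P.~Br\"and\'en and J.~Huh, \emph{Lorentzian polynomials}, Ann. of Math. 192 (2020), 821--891.

\bibitem{CCLMZ} F.~Castillo, Y.~Cid-Ruiz, B.~Li, J.~Monta\~no and N.~Zhang, \emph{When are multidegrees positive?}, Adv. Math. 374 (2020), 107382.

\bibitem{CMM} Y.~Cid-Ruiz, F.~Mohammadi and L.~Monin, \emph{Multigraded algebras and multigraded linear series}, arXiv preprint, 2021.

\bibitem{DRWXZ} T.~Darvas, R.~Reboulet, D.~Witt Nystr\"om, M.~Xia and K.~Zhang, \emph{Transcendental Okounkov bodies}, arXiv preprint, 2023.

\bibitem{Ful} W.~Fulton, \emph{Introduction to toric varieties}, Princeton University Press, 1993.

\bibitem{HN} H.~Hatami and S.~Norine, \emph{Undecidability of linear inequalities in graph homomorphism densities}, J. Amer. Math. Soc. 24 (2011), 547--565.

\bibitem{HHMWW} D.~Huang, J.~Huh, M.~Micha{\l}ek, B.~Wang and S.~Wang, \emph{Realizations of homology classes and projection areas}, arXiv:2505.08881.

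\bibitem{Huh12} J.~Huh, \emph{Milnor numbers of projective hypersurfaces and the chromatic polynomial of graphs}, J. Amer. Math. Soc. 25 (2012), 907--927.

\bibitem{Huh26} J.~Huh, \emph{Volume polynomials}, arXiv:2601.13249.

\bibitem{HMWX} J.~Huh, M.~Micha{\l}ek, B.~Wang and J.~Xiao, \emph{Correlation inequalities for volume polynomials}, arXiv:2610.34562.

\bibitem{JL} C.~Jiang and Z.~Li, \emph{Algebraic reverse Khovanskii--Teissier inequality via Okounkov bodies}, Math. Z. 305 (2023).

\bibitem{Jones} J.~P.~Jones, \emph{Universal Diophantine equation}, J. Symbolic Logic 47 (1982), 549--571.

\bibitem{KK} K.~Kaveh and A.~G.~Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. 176 (2012), 925--978.

\bibitem{LM} R.~Lazarsfeld and M.~Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 783--835.

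\bibitem{LX} B.~Lehmann and J.~Xiao, \emph{Correspondences between convex geometry and complex geometry}, \'Epijournal G\'eom. Alg\'ebrique 1 (2017).

\bibitem{Sch} R.~Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, second edition, Cambridge University Press, 2014.

\bibitem{Sh} G.~C.~Shephard, \emph{Inequalities between mixed volumes of convex sets}, Mathematika 7 (1960), 125--138.

\bibitem{Tos} V.~Tosatti, \emph{Transcendental Morse inequality on K\"ahler manifolds}, arXiv:2608.30153.

\bibitem{Wilms} R.~Wilms, \emph{On the additivity of Newton--Okounkov bodies}, arXiv:2207.09229.

\bibitem{Zeng} X.~Zeng, \emph{Inequalities for intersection numbers from Hodge--Riemann relations}, arXiv:2611.17841.

\end{thebibliography}

\end{document}
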